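\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{\it Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Exp}{\mathbb E}
\DeclareMathOperator{\Prob}{\mathbb P}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\newcommand{\tom}{\tilde\omega}

\begin{document}

\title{{\bf A Switching Argument and the Moments of \\
Longest Increasing Subsequences in Any Dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a concentration inequality for maximal path weights in an independent, translation invariant environment. It improves the martingale bound by more than any power of the logarithm. Combined with a renormalization, it shows that in every dimension $d$ the length of the longest increasing subsequence of $N$ random points differs from its first order asymptotics by $O(N^{\chi/d})$ with $\chi<1/2$, in the sense of all moments. For first passage percolation on $\Z^d$, and for the corner growth model with general weights, it gives the variance bound $N^{1-c/\log\log N}$ with no assumption on the limit shape.
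\end{abstract}

\section{Introduction}\label{sec-intro}

In \cite{BDJ}, Baik, Deift and Johansson determined the fluctuations of the longest increasing subsequence of a random permutation. Let $\ell_{N,d}$ be the size of the longest chain, for the coordinatewise order, among $N$ independent uniform points of $[0,1]^d$. Equivalently, $\ell_{N,d}$ is the length of the longest common subsequence of $d$ independent uniform permutations, and $d=2$ is the classical case. The result of \cite{BDJ} is that $(\ell_{N,2}-2\sqrt N)/N^{1/6}$ converges, with all its moments, to the Tracy--Widom distribution. In particular,
\begin{equation}\label{i1}
 \Exp\bigl|\ell_{N,2}-2\sqrt N\bigr|^q=O(N^{q/6}),\qquad q\ge1.
\end{equation}
In \cite{BDR}, Baik, Deift and Rains extended the convergence of moments to all rows of the associated Young diagram, and indicated how their method bears on the growth model with geometric weights of \cite{Jo}. All of these results start from determinantal formulae. No such formula is known when $d\ge3$, or for growth models with general weights, and there the basic question is how much of \eqref{i1} survives.

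The problem for $d\ge3$ was raised in \cite{St}. In \cite{BW}, Bollob\'as and Winkler showed that $\ell_{N,d}/N^{1/d}$ tends to a constant $c_d$. Measure the fluctuations as a power $s^\chi$ of the length scale $s=N^{1/d}$, so that \eqref{i1} says $\chi=1/3$ for $d=2$. In \cite{BB}, Bollob\'as and Brightwell proved that $\ell_{N,d}-c_ds$ is at most of order $s^{1/2}$ up to logarithms, and Talagrand \cite{Ta} removed the logarithms for the deviations from the median. The exponent $1/2$ is that of a sum of $s$ independent terms. To our knowledge it has not been lowered for any $d\ge3$.

The same exponent is an obstacle in lattice models. For the first passage time $T(0,x)$ on $\Z^d$, Kesten \cite{Ke2} proved that $\Var T(0,x)=O(|x|)$. Benjamini, Kalai and Schramm \cite{BKS} improved this to
\begin{equation}\label{i2}
 \Var T(0,x)=O\bigl(|x|/\log|x|\bigr)
\end{equation}
for two-valued weights. The bound \eqref{i2} was extended to general weights in \cite{BR,DHS1,DHS2}, and to directed models in \cite{Gr}. These proofs use hypercontractivity or a logarithmic Sobolev inequality, which yields a single logarithm. The closest work to ours is that of Basu, Sidoravicius and Sly \cite{BSS}, who obtain a polynomial improvement for planar, rotationally invariant models by a multi-scale argument.

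In this paper we prove a general concentration inequality, Theorem \ref{mainthm}, by a different mechanism. Cut space into slabs. If the variance of a passage time is close to the sum of the variances due to the individual slabs, then the passage time is nearly a sum of independent terms. We compare it with a translate of itself, chosen so that many of these terms are partly, but not fully, correlated with their translates. By the van den Berg--Kesten inequality, the correlation forces the two geodesics to meet. But two geodesics that meet twice can exchange the parts in between, and this rules out partial correlation. Hence a fixed fraction of the variance is lost at each scale. The inequality has the following consequences:
\begin{enumerate}
\item[(S1)] For every $d\ge2$ there is $\chi<1/2$ such that
\[
 \Exp\bigl|\ell_{N,d}-c_dN^{1/d}\bigr|^q=O(N^{q\chi/d}),\qquad q\ge1
\]
(see Theorem \ref{thmmom}).
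\item[(S2)] For first passage percolation on $\Z^d$, $d\ge2$, the bound \eqref{i2} improves to $O(|x|^{1-c/\log\log|x|})$ (see Theorem \ref{thmfpp}).
\item[(S3)] The same bound holds for the corner growth model with general weights, in the diagonal direction (see Theorem \ref{thmlpp}).
\end{enumerate}
We do not determine the exponent in (S1), and we obtain no limit law. The bounds in (S2) and (S3) stop short of a power saving.

Several ingredients are borrowed. Comparing a passage time with its translates goes back to \cite{BKS}. The absence of an additive part is the defining property of a black noise, which was established for the directed landscape in \cite{HP}. The passage from Theorem \ref{mainthm} to (S1) follows the general plan of \cite{BSS}, in which a gain over a bounded range of scales is iterated. The doubling argument for the median is in the spirit of \cite{Rh,Al}.

Section \ref{sec-conc} contains the concentration inequality. In Section \ref{sec-mom} we deduce (S1) from a tail estimate, which is proved in Section \ref{sec-tail}. The variance estimate behind Theorem \ref{mainthm} is proved in Section \ref{sec-switch}, and Section \ref{sec-growth} treats the lattice models.

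\section{Concentration inequality}\label{sec-conc}

The \emph{environment} $\omega$ is one of the following: i.i.d.\ real weights on the vertices of $\Z^d$, i.i.d.\ real weights on its edges, or a homogeneous Poisson process in $\R^d$ whose points all carry the same positive weight. We call the vertices, edges or Poisson points \emph{sites}. In the lattice case, the \emph{paths} are either all nearest neighbor paths or all those with nondecreasing coordinates. In the Poisson case they are the polygonal lines with nondecreasing coordinates. The weight of a path is the sum of the weights of the sites it visits, counted with multiplicity and omitting the initial point. Let $T_\omega(u,v)$ be the maximal weight of a path from $u$ to $v$. We assume that the maxima are almost surely attained. Fix an endpoint $x$ and set
\[
 f(\omega)=T_\omega(0,x).
\]
The \emph{geodesic} $\gamma(\omega)$ is a self-avoiding maximizer, selected by a fixed measurable rule.

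Let $h$ be a linear form on $\R^d$, which we call the \emph{level}. The level of an edge is that of its midpoint. Let $y\ne0$ satisfy $h(y)=0$, with $y\in\Z^d$ in the lattice case. For an interval $I$, the \emph{slab} $I$ is the set of sites with level in $I$. Let $\tau_I$ translate the weights in this slab by $y$, leaving the others in place. It preserves the law of $\omega$.

An event $\G$ is called \emph{$(n,K)$-regular} if there are a set $\mathcal P$ of pairs of points, a function $\Phi$ on $\mathcal P$ and a set $\mathcal T\subset\R^d$ such that the following hold for every $\omega\in\G$.
\begin{enumerate}
\item[(i)] $|T_\omega(u,v)-\Phi(u,v)|\le1$ for all $(u,v)\in\mathcal P$.
\item[(ii)] The geodesic can be cut at points $0=u_0,u_1,\dots,u_n=x$ so that its $k$th piece has levels in $(k-2,k+1)$. For $i,i'\in\{0,1\}$, the pair $(u_{k-1}+iy,u_k+i'y)$ lies in $\mathcal P$, and its $\Phi$-value is within $1$ of $\Phi(u_{k-1},u_k)$.
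\item[(iii)] $\gamma(\omega)\subset\mathcal T$, and $\mathcal T\cap(\mathcal T+ry)=\emptyset$ for all $r\ge n^K$.
\end{enumerate}

\begin{thm}\label{mainthm}
There is an absolute constant $c_0>0$, and for each $K$ a number $n_0(K)$, with the following property. If $n\ge n_0(K)$, the event $\G$ is $(n,K)$-regular and $\Prob(\G^c)\le\delta$, then for some $m\in\R$,
\begin{equation}\label{main}
 \Prob\bigl(|f-m|>u\,n^{1/2-c_0/\log\log n}\bigr)\le2e^{-u^2}+n^{\log n}\delta,
 \qquad 1\le u\le n^{1/10}.
\end{equation}
\end{thm}

\begin{rem}
The constants do not depend on the model. We may therefore choose the units of level and of weight freely, and apply the theorem to blocks of any size. This is what turns \eqref{main} into a power saving in Section \ref{sec-tail}.
\end{rem}

Let $D(\omega,\omega')$ be the number of slabs $[k,k+1)$, $-1\le k\le n$, on which $\omega$ and $\omega'$ differ.

\begin{lem}\label{lem0}
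\begin{enumerate}
\item[(a)] If $\omega,\omega'\in\G$, then $|f(\omega)-f(\omega')|\le6D(\omega,\omega')$.
\item[(b)] Let $I=[a,b)$ with integers $1\le a<b\le n$, $b-a\ge2$. If $\omega$ and $\tau_I\omega$ lie in $\G$, then $f(\tau_I\omega)\ge f(\omega)-12$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) At most $3D(\omega,\omega')$ pieces of $\gamma(\omega)$ visit a slab on which the environments differ. Replace each by an optimal path for $\omega'$ with the same endpoints. By (i), each replacement loses at most $2$. Now exchange the roles of $\omega$ and $\omega'$.

(b) Translate $u_a,\dots,u_{b-1}$ by $y$, together with the pieces $a+2,\dots,b-1$, which lie in the slab $I$. The pieces numbered below $a$ or above $b+1$ avoid this slab, and we keep them. Replace the remaining pieces, at most four, by optimal paths for $\tau_I\omega$ between the new cut points. By (i) and (ii), each loses at most $3$.
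\end{proof}

We may assume $\G\neq\emptyset$. Set
\[
 F(\omega)=\inf_{\omega'\in\G}\bigl(f(\omega')+6D(\omega,\omega')\bigr).
\]
This function is universally measurable, equals $f$ on $\G$, and satisfies the inequality in (a) for all pairs of environments. For an interval $J$, write $\Prob_J,\Exp_J,\Var_J$ for the quantities conditioned on the environment outside the slab $J$, and put $\beta_J=\Prob_J(\G^c)$. Let
\[
 M=\lceil\log^2n\rceil,\qquad v_j=36(1-\epsilon)^{j-1}M^j .
\]
The following estimate is proved in Section \ref{sec-switch}.

\begin{prop}\label{propvar}
There are absolute constants $0<\epsilon<1/2$ and $C_0$ such that the following holds for $n\ge n_0(K)$. Let $j\ge1$, and let $J=[a,a+M^j)\subset[0,n)$ with $a\in\Z$. On the event $\beta_J\le n^{-6j}$,
\[
 \Var_JF\le v_j,\qquad \Exp_J(F-\Exp_JF)^4\le C_0v_j^2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Choose $j$ with $n^{1/5}\le M^j\le n^{1/4}$. Then $j\ge\log n/(11\log\log n)$. Partition $[-1,n+1)$ into intervals $J\subset[0,n)$ of length $M^j$ and at most $M^j+2$ unit intervals. Revealing these slabs one at a time writes $F-\Exp F$ as a martingale with increments bounded by $6n^{1/4}$. By Jensen's inequality and Proposition \ref{propvar}, the sum of their conditional variances is at most
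\[
 nM^{-j}v_j+36(M^j+2)+36n^2\sum_J\Prob\bigl(\beta_J>n^{-6j}\,\big|\,\text{the slabs revealed before }J\bigr).
\]
Since $\Exp\beta_J\le\delta$, the last term has mean at most $36n^{3+6j}\delta$. Outside an event of that probability it is at most $1$, and then the whole sum is at most $W=\frac19n^{1-2c_0/\log\log n}$, with $c_0=\epsilon/30$.

Freedman's inequality \cite{Fr} bounds by $2\exp(-a^2/(2W+12n^{1/4}a))$ the probability that the martingale exceeds $a$ in modulus while the sum of conditional variances is at most $W$. Take $a=3u\sqrt W$. As $F=f$ on $\G$ and $1+36n^{3+6j}\le n^{\log n}$, we obtain \eqref{main} with $m=\Exp F$.
\end{proof}

\section{Bounds for moments}\label{sec-mom}

In this section we prove (S1), using the tail estimate of Proposition \ref{proptail} below.

\begin{thm}\label{thmmom}
For every $d\ge2$ there is $\chi<1/2$ such that, for every $q\ge1$,
\begin{equation}\label{mom}
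 \Exp\bigl|\ell_{N,d}-c_dN^{1/d}\bigr|^q\le C_{d,q}\,N^{q\chi/d},\qquad N\ge1.
\end{equation}
\end{thm}

\begin{rem}
In particular $\Var\ell_{N,d}=O(N^{2\chi/d})$ and $\Exp\ell_{N,d}=c_dN^{1/d}+O(N^{\chi/d})$. Thus both the fluctuations and the error in the mean are polynomially smaller than the bounds in \cite{BB}.
\end{rem}

\begin{proof}
Write $\ell_N=\ell_{N,d}$, and realize all these variables on one sequence of uniform points. Let $\Pi$ be an independent Poisson variable with mean $N$. Proposition \ref{proptail}, with $s=N^{1/d}$, gives \eqref{mom} for $\ell_\Pi$. It remains to bound $\ell_\Pi-\ell_N$.

Let $N^+=\max(N,\Pi)$ and $N^-=\min(N,\Pi)$. Select a longest chain among the first $N^+$ points by a rule that ignores their labels. Then $|\ell_\Pi-\ell_N|$ is at most the number of points of this chain with label above $N^-$. Given $\Pi$ and the unlabelled points, this number is hypergeometric with mean $Y=\ell_{N^+}|\Pi-N|/N^+$, so its $q$th moment is at most $C(1+Y^q)$.

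Since $\Prob(\Pi\ge N)$ is bounded below and $\ell_N$ increases with $N$, we have $\|\ell_{N^+}\|_{2q}\le C\|\ell_\Pi\|_{2q}\le CN^{1/d}$. Also $\|\Pi-N\|_{2q}\le C\sqrt N$. Hence $\|Y\|_q\le CN^{1/d-1/2}\le C$, and $\|\ell_\Pi-\ell_N\|_q$ is bounded.
\end{proof}

\section{Tail estimates}\label{sec-tail}

Take a Poisson process of intensity one in $\R^d$. For $u\le v$, let $L(u,v)$ be the size of the longest chain in the box $[u,v]$. With $\one=(1,\dots,1)$, set
\[
 L(s)=L(0,s\one),\qquad X(s)=L(s)-c_ds,\qquad g(v)=c_d(v_1\cdots v_d)^{1/d}.
\]
Diagonal maps of determinant one preserve both the process and the order. Hence $L(u,v)-g(v-u)$ has the law of $X(s)$, where $s$ is the geometric mean of the sides of the box. Let
\[
 \psi(\lambda)=\exp\bigl(-(\log\lambda)^3\bigr),\qquad\lambda\ge1,
\]
and note that $\psi(\lambda\lambda')\le\psi(\lambda)\psi(\lambda')$.

\begin{prop}\label{proptail}
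There are $\chi<1/2$ and $Q_0$ such that
\[
 \Prob\bigl(|X(s)|>\lambda Q_0s^\chi\bigr)\le\psi(\lambda),\qquad s,\lambda\ge1.
\]
\end{prop}

Let $\mu(s)$ be a median of $L(s)$. We use two known facts. First, $\mu(s)=c_ds+O(s^{1/2}\log^2s)$, by \cite{BB}. Second, $\Prob(|L(s)-\mu(s)|>r)\le4\exp(-r^2/(4\mu(s)+4r))$, by \cite[Section 7.1]{Ta} applied to a fine subdivision of the box. Together they give an $r_0$ such that
\begin{equation}\label{apriori}
 \Prob(|X(s)|>r)\le\exp(-r^{1/4}),\qquad r\ge\max(s^{0.6},r_0).
\end{equation}

In this section $C,c>0$ depend only on $d$. We fix an integer $n$, large in terms of $d$, and then $T_0$, large in terms of $d$ and $n$. Put $\chi=\frac12-1/\log_2n$, so that $\chi\ge0.4$. For $0<\kappa\le1$ and $Q\ge2$, let
\[
 \sigma(s)=Q(s^\chi+\kappa s^{0.6})\quad(s\ge1),\qquad \sigma(s)=\sigma(1)\quad(s<1),
\]
and consider the statement
\[
 H(Q):\qquad \Prob\bigl(|X(s)|>\lambda\sigma(s)\bigr)\le\psi(\lambda)\quad\text{for all }s\ge0,\ \lambda\ge1 .
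\]

\begin{prop}\label{prophalf}
There is $Q_0$, independent of $\kappa$, such that $H(Q)$ implies $H(Q/2)$ whenever $Q\ge Q_0$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{proptail}]
For each $\kappa$, \eqref{apriori} shows that $H(Q)$ holds for large $Q$. Repeated use of Proposition \ref{prophalf} gives $H(Q_0)$. Now let $\kappa\to0$.
\end{proof}

For the rest of the section we assume $H(Q)$. Let $T\ge T_0/2$ and $t=T/n$. Then $\sigma(T)\ge\frac12\sqrt n\,\sigma(t)$.

Write $v=\bar v\one+v^\perp$, where the \emph{height} $\bar v$ is the mean of the coordinates. For $v\ge0$, the inequality of the arithmetic and geometric means and compactness give
\begin{equation}\label{curv1}
 g(v)\le c_d\bar v-c|v^\perp|^2/\bar v .
\end{equation}
For $|v^\perp|\le\bar v/2$, Taylor's formula gives
\begin{equation}\label{curv2}
 g(v)\ge c_d\bar v-C\frac{|v^\perp|^2}{\bar v},\qquad
 \Bigl|\frac{\partial g}{\partial\bar v}-c_d\Bigr|\le C\frac{|v^\perp|^2}{\bar v^2},\qquad
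 |\nabla_{v^\perp}g|\le C\frac{|v^\perp|}{\bar v}.
\end{equation}

Let $\Lambda\ge1$ be a parameter such that $\Delta:=\Lambda\sigma(t)\le T^{0.7}$. Set
\[
 w=\sqrt{t\Delta},\qquad R=n^2,\qquad t'=t/R^2,\qquad\rho=w/R=\sqrt{t'\Delta}.
\]
By the choice of $T_0$, the ratio $\Delta/t'$ is as small as we wish, and hence so are $\rho/t'$ and $Rw/t$. For $p\in\R^d$, let
\[
 p^\pm=p\pm5t'\one,\qquad Z(p)=\{u:|\bar u-\bar p|\le t',\ |u^\perp-p^\perp|\le\rho\}.
\]

\begin{lem}\label{lemconn}
Let $\theta\ge1$. Outside an event of probability $C\psi(\theta\Lambda)$, all $u\in Z(p)$ satisfy
\begin{equation}\label{conn}
 L(u,p^+)\ge c_d(\bar p+5t'-\bar u)-C\theta\Delta,\qquad
 L(p^-,u)\ge c_d(\bar u-\bar p+5t')-C\theta\Delta .
\end{equation}
\end{lem}

\begin{proof}
By symmetry it suffices to prove the first inequality. Let $t_i=2^{-i}t'$ and $\rho_i=2^{-0.6i}\rho$, so that $\rho_i^2/t_i=2^{-0.2i}\Delta$. Let $I$ be the largest $i$ with $t_i\ge64\Delta$. Then $\rho_i\le t_i/8$ for $i\le I$.

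Choose sets $\mathcal N_i\subset Z(p)$ of size at most $C2^{di}$, with $\mathcal N_0=\{p\}$, such that every $u\in Z(p)$ has a point $p_i\in\mathcal N_i$ with $|\bar u-\bar p_i|\le t_i$ and $|u^\perp-p_i^\perp|\le\rho_i$. Put $z_i=p_i+5t_i\one$. For $i<I$, the step $z_i-z_{i+1}$ has height in $[t_i,4t_i]$ and transversal part at most $2\rho_i$. By \eqref{curv2} and $H(Q)$, and because $\sigma(4t_i)\le2^{-0.4i}\sigma(t)$,
\[
 L(z_{i+1},z_i)\ge c_d(\bar z_i-\bar z_{i+1})-C2^{-0.2i}\theta\Delta
\]
except with probability $\psi(2^{0.2i}\theta\Lambda)$. There are at most $C4^{di}$ such steps, and $\sum_i4^{di}\psi(2^{0.2i})<\infty$. So all the inequalities hold outside an event of probability $C\psi(\theta\Lambda)$. Add them, and note that $u\le z_I$ and $\bar z_I-\bar u\le C\Delta$.
\end{proof}

Let $\mathcal N$ be the grid of points $jt'\one+z$, where $j\in\Z$ and $z$ runs over a lattice in $\one^\perp$ with covering radius $\rho$ and minimal distance at least $c\rho$. Every $u$ lies in $Z(p)$ for some $p\in\mathcal N$, and we may take $\bar p=\bar u$ when $\bar u\in t'\Z$. Write
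\[
 r(p,q)=1+(|p^\perp|+|q^\perp|)/(Rw).
\]
Let $E_k(\theta)$ be the event that the following hold for all $p,q\in\mathcal N$ with heights within $t'$ of $[(k-1)t,kt]$:
\begin{itemize}
\item \eqref{conn} holds at $p$ and at $q$, with $\theta r(p,q)$ in place of $\theta$;
\item $|L-g|\le2\theta r(p,q)\Delta$ for each of $[p^-,q^+]$ and $[p^+,q^-]$ that is a nonempty box.
\end{itemize}
These boxes have mean side at most $2t$. At most $n^Cj^{2d}$ pairs have $j\le r(p,q)<j+1$. Hence, by Lemma \ref{lemconn} and $H(Q)$,
\begin{equation}\label{Ek}
 \Prob(E_k(\theta)^c)\le n^C\psi(\theta\Lambda).
\end{equation}
The events $E_k(\theta)$ and $E_l(\theta)$ depend on disjoint regions, and so are independent, when $|k-l|\ge2$.

\begin{lem}\label{lemblock}
\begin{enumerate}
\item[(a)] On $E_k(\theta)$, if $\bar u=(k-1)t$, $\bar v=kt$ and $|u^\perp|,|v^\perp|\le Rw$, then $|L(u,v)-g(v-u)|\le C\theta\Delta$.
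\item[(b)] Let $m\in\{n,2n\}$. Suppose that $E_k(\theta_k)$ holds for $1\le k\le m$, and that $\Theta=\sum\theta_k\le n^2$. Then $|X(mt)|\le C\Theta\Delta$. If all $\theta_k=1$, every geodesic from $0$ to $mt\one$ lies in $\{|u^\perp|\le Rw/2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u\le v$ have heights in $[(k-1)t,kt]$, with $u\in Z(p)$ and $v\in Z(q)$. Concatenating chains gives
\begin{equation}\label{up}
 L(u,v)\le L(p^-,q^+)-L(p^-,u)-L(v,q^+)+2 .
\end{equation}
In case (a) we take $\bar p=\bar u$ and $\bar q=\bar v$, and we also have
\[
 L(u,v)\ge L(u,p^+)+L(p^+,q^-)+L(q^-,v)-2.
\]
By \eqref{curv2}, $g(q-p\pm10t'\one)\mp10c_dt'$ differs from $g(v-u)$ by at most
\[
 Ct'(Rw/t)^2+CRw\rho/t\le C\Delta .
\]
This proves (a).

For general $u\le v$ as above, \eqref{up} and \eqref{curv1} give
\[
 L(u,v)\le c_d(\bar v-\bar u)-c|v^\perp-u^\perp|^2/t+C\theta\Delta\,r(u,v).
\]
Let $\xi Rw$ be the maximum of $|u^\perp|$ along a geodesic from $0$ to $mt\one$. Cut the geodesic at the heights $kt$ and at a point where this maximum is attained. Summing the last inequality over the pieces and using the Cauchy--Schwarz inequality, we get
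\[
 X(mt)\le-c\,\xi^2n^3\Delta+C\Theta\Delta(1+\xi).
\]
On the other hand, (a) applied along the diagonal gives $X(mt)\ge-C\Theta\Delta$. Both claims in (b) follow, since $n$ is large.
\end{proof}

Put $\lambda_1=\exp((\log n)^{3/4})$.

\begin{lem}\label{lemconc}
If $T\ge T_0/2$, $1\le\lambda\le\exp(\log^2n)$ and $\lambda\sigma(T)\le T^{0.65}$, then
\[
 \Prob\bigl(|L(T)-\mu(T)|>\lambda\lambda_1^{-2}\sigma(T)\bigr)\le\psi(\lambda)/10 .
\]
\end{lem}

\begin{proof}
Take $\Lambda=\lambda\lambda_1$, so that $\Delta\le T^{0.7}$. Give each Poisson point the weight $1/(C_1\Delta)$, with $C_1=C_1(d)$ large. Let $h(u)=\bar u/t$ and $x=T\one$, and let $y\perp\one$ have length $\rho$. Let $\G$ be the event that $E_1(1),\dots,E_n(1)$ hold and that no Poisson point has integer level.

Let $\mathcal P$ consist of the pairs in Lemma \ref{lemblock}(a), $1\le k\le n$, and put $\Phi(u,v)=g(v-u)/(C_1\Delta)$ and $\mathcal T=\{|u^\perp|\le Rw/2\}$. On these pairs, moving an endpoint by $y$ changes $g$ by at most $CRw\rho/t=C\Delta$. Also $Rw=n^4|y|$. Hence Lemma \ref{lemblock} shows that $\G$ is $(n,5)$-regular.

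By \eqref{Ek} we may take $\delta=n^C\psi(\lambda_1)\psi(\lambda)$. Apply Theorem \ref{mainthm} with $u=2\log^3n$. Since $\psi(\lambda_1)=\exp(-(\log n)^{9/4})$, the right side of \eqref{main} is at most $\psi(\lambda)/10$. The corresponding deviation of $L(T)$ is
\[
 C_1u\lambda\lambda_1\sigma(t)\,n^{1/2-c_0/\log\log n}\le\tfrac12\lambda\lambda_1^{-2}\sigma(T).
\]
As the probability is less than $1/2$, the center of concentration is within this deviation of $\mu(T)$.
\end{proof}

\begin{lem}\label{lemmed}
Let $A(s)=c_ds-\mu(s)$. Then $|A(S)|\le\sigma(S)/4$ for all $S\ge T_0$.
\end{lem}

\begin{proof}
Let $\alpha=\sup_{S\ge T_0}|A(S)|/\sigma(S)$, which is finite by $H(Q)$. We claim that for $S\ge T_0$,
\begin{equation}\label{dbl}
 |A(S)|\le\tfrac12\sup_{S\le S'\le2S}|A(S')|+\sigma(S)/100 .
\end{equation}
This gives $\alpha\le2^{-0.4}\alpha+1/100$, and hence $\alpha\le1/4$.

If $\sigma(S)>100S^{0.6}$, then \eqref{dbl} follows from \eqref{apriori}. Otherwise Lemma \ref{lemconc} applies with $\lambda=\lambda_1$. Writing $e=\sigma(S)/\lambda_1$, it gives
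\begin{equation}\label{conc1}
 \Prob(|L(S)-\mu(S)|>e)\le\psi(\lambda_1).
\end{equation}
As $L(2S)$ is at least the sum of two copies of $L(S)$, we get $\mu(2S)\ge2\mu(S)-2e$. Thus $-A(S)\le-A(2S)/2+e$.

For the other direction, define $T$ by $T+5t'=S$, and take $\Lambda=\lambda_1$. On $\bigcap_{k\le2n}E_k(1)$, a geodesic from $0$ to $2T\one$ crosses the height $T$ inside $Z(p)$, where $p\in\mathcal N$, $\bar p=T$ and $|p^\perp|\le Rw$. By \eqref{conn},
\[
 L(2T)\le L(0,p^+)+L(p^-,2T\one)-10c_dt'+C\Delta .
\]
There are at most $n^C$ such points $p$. Both boxes have mean side $S$, so both variables are stochastically at most $L(S)$. By \eqref{Ek} and \eqref{conc1}, with probability greater than $1/2$ we have
\[
 L(2T)\le2\mu(S)+2e-10c_dt'+C\Delta.
\]
Hence $A(S)\le A(2T)/2+e+C\Delta$. Since $\Delta\le2\lambda_1\sigma(S)/\sqrt n$, this proves \eqref{dbl}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prophalf}]
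We must show that $\Prob(|X(T)|>\lambda\sigma(T)/2)\le\psi(\lambda)$. For $T\le T_0$ this follows from \eqref{apriori} if $Q_0$ is large in terms of $T_0$. For $T>T_0$ and $\lambda\sigma(T)>2T^{0.6}$ it also follows from \eqref{apriori}. In the remaining range we distinguish two cases.

{\bf Case (i): $\lambda\le\exp(\log^2n)$.} Combine Lemmas \ref{lemconc} and \ref{lemmed}.

{\bf Case (ii): $\lambda>\exp(\log^2n)$.} Take $\Lambda=\lambda/n$ and $\theta=n^{1.1}$, and consider the indices $1\le k\le n$. By \eqref{Ek}, the probability that some $E_k(\theta)$ fails is at most
\[
 n^C\psi(n^{0.1})\psi(\lambda)\le\psi(\lambda)/2.
\]
The probability that $E_k(1)$ and $E_l(1)$ both fail for some $k,l$ with $|k-l|\ge2$ is at most
\[
 n^C\psi(\lambda/n)^2\le\psi(\lambda)/2.
\]
Outside these two events at most two of the $E_k(1)$ fail, so Lemma \ref{lemblock}(b) applies with $\Theta\le3n^{1.1}$. It gives $|X(T)|\le Cn^{0.1}\lambda\sigma(t)\le\lambda\sigma(T)/2$.
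\end{proof}

\section{Switching of geodesics}\label{sec-switch}

In this section we prove Proposition \ref{propvar}, by induction on $j$. The absolute constants are chosen in the order $C_0$, $H$, $q_0$, $c_1$, $m$, $\epsilon$, and then $n$ is taken large in terms of $K$.

For $j=1$, the bounded difference inequality shows that $F-\Exp_JF$ is subgaussian with variance parameter $9M$. Its variance is therefore at most $v_1$, and its fourth moment at most $v_1^2$.

Let $j\ge2$. Fix the environment outside $J$ so that $\beta:=\beta_J\le n^{-6j}$. From now on, probabilities and norms refer to $\Prob_J$. Divide $J$ into consecutive intervals $J_1,\dots,J_M$ of length $M^{j-1}$. Let $\omega_k$ be the environment in the slab $J_k$, and write
\[
 \Exp_k=\Exp_{J_k},\qquad G_k=F-\Exp_kF,\qquad v=v_{j-1}\ge M .
\]
By Markov's inequality, $\Prob(\beta_{J_k}>n^{-6(j-1)})\le n^{-6}$. Since $|G_k|\le6n$, the induction hypothesis gives
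\begin{equation}\label{ind}
 \|\Exp_kG_k^2\|_2\le(1+\epsilon)v,\qquad \Exp G_k^4\le2C_0v^2 .
\end{equation}

The martingale differences of $F$ are $d_k=\Exp(G_k\mid\omega_1,\dots,\omega_k)$. The martingale form of Rosenthal's inequality \cite{Bu} states that, for an absolute constant $C_R\ge1$,
\[
 \Exp\Bigl(\sum d_k\Bigr)^4\le C_R\Bigl[\Exp\Bigl(\sum\Exp(d_k^2\mid\omega_1,\dots,\omega_{k-1})\Bigr)^2+\sum\Exp d_k^4\Bigr].
\]
By \eqref{ind} the right side is at most $C_R(4M^2+2C_0M)v^2$. With $C_0=20C_R$ and $M$ large, this is at most $C_0v_j^2$. This proves the bound on the fourth moment.

It remains to bound the variance. Suppose, for a contradiction, that
\begin{equation}\label{contra}
 \Var F>v_j=(1-\epsilon)Mv .
\end{equation}
Let $\phi_k=\Exp(F\mid\omega_k)-\Exp F=\Exp(G_k\mid\omega_k)$, which is a function of $\omega_k$. In the orthogonal decomposition $F=\sum_SF_S$ over subsets $S$ of the $M$ slabs, we have $\phi_k=F_{\{k\}}$ and $G_k=\sum_{S\ni k}F_S$. Therefore
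\[
 \sum_k\|\phi_k\|_2^2+\sum_k\|G_k\|_2^2\ge2\Var F .
\]
By \eqref{ind} and \eqref{contra}, the nonnegative numbers $(1+\epsilon)v-\|\phi_k\|_2^2$ have sum at most $4\epsilon Mv$. So at least half of the indices $k$ satisfy
\begin{equation}\label{good}
 (1-7\epsilon)v\le\|\phi_k\|_2^2\le(1+\epsilon)v,\qquad
 \|G_k-\phi_k\|_2^2\le8\epsilon v,\qquad \|\phi_k\|_4^4\le2C_0v^2 .
\end{equation}
We call $k$ \emph{good} if \eqref{good} holds and $1<k<M$.

Write $\tau=\tau_J$. It acts separately on each $\omega_k$ and preserves $\Prob$. For $r\ge1$, put
\[
 D_k(r)=\|\phi_k-\phi_k\circ\tau^r\|_2/\|\phi_k\|_2 .
\]
By the triangle inequality, $D_k(2r)\le2D_k(r)$.

In the next two lemmas, $\omega$ and $\tom$ are two environments, each of law $\Prob$, which agree in the slab $J_k$. Their common part $\omega_k$ is independent of all their other weights, and $\Prob_k$ denotes probability given those other weights. We say that the geodesics \emph{meet in $J_k$} if $\gamma(\omega)$ and $\gamma(\tau^r\tom)-ry$ have a common site in that slab.

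\begin{lem}\label{lemBK}
For all $a,a'\in\R$,
\[
 \Prob_k\bigl(f(\omega)\ge a,\ f(\tau^r\tom)\ge a'\bigr)
 \le\Prob_k\bigl(f(\omega)\ge a\bigr)\Prob_k\bigl(f(\tau^r\tom)\ge a'\bigr)+\Prob_k(\text{meet in }J_k).
\]
\end{lem}

\begin{proof}
As a function of $\omega_k$, each of the two passage times is a maximum, over a family of finite sets of sites, of a constant plus the total weight of the set. If both inequalities hold and the geodesics do not meet, the inequalities are witnessed by disjoint sets. The probability of such a disjoint occurrence is at most the product of the two probabilities, by the van den Berg--Kesten inequality. For the Poisson process see \cite{Be}.

For general lattice weights, we recall the argument of \cite{BK}. By monotone limits we may take the families finite. Go through the sites one at a time. At the site $e$, let the second family use an independent copy $\omega_e'$ in place of $\omega_e$, and drop the requirement of disjointness at $e$. Given all other weights, the event before this step is either certain, and remains so, or has the form $\{\omega_e\ge\alpha\}\cup\{\omega_e\ge\alpha'\}$. In the latter case it afterwards contains $\{\omega_e\ge\alpha\}\cup\{\omega'_e\ge\alpha'\}$. So the probability never decreases, and at the end the two families are independent.
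\end{proof}

\begin{lem}\label{lemmeet}
There is an absolute constant $q_0>0$ such that, if $k$ is good and $D_k(r)\le1$, then $\Prob_k(\text{meet in }J_k)\ge q_0$ outside an event of probability $17\sqrt\epsilon$.
\end{lem}

\begin{proof}
Put $G=G_k(\omega)$, $G'=G_k(\tau^r\tom)$, $\phi=\phi_k(\omega_k)$ and $\phi'=\phi_k(\tau^r\omega_k)$. Since $D_k(r)\le1$, we have $\Exp\phi\phi'\ge\frac12(1-7\epsilon)v$. By \eqref{good} and Markov's inequality, outside an event of probability $16\sqrt\epsilon+2\beta/\epsilon\le17\sqrt\epsilon$ we have
\[
 \Exp_k(G-\phi)^2\le\sqrt\epsilon\,v,\qquad \Exp_k(G'-\phi')^2\le\sqrt\epsilon\,v,\qquad
 \Prob_k(\omega\notin\G\text{ or }\tau^r\tom\notin\G)\le\epsilon .
\]
Fix the weights off $J_k$ so that these hold.

Let $[\,\cdot\,]$ denote truncation to the interval $[-H\sqrt v,H\sqrt v]$. By the fourth moment bound in \eqref{good}, $\|\phi-[\phi]\|_2\le\sqrt{2C_0v}/H$. Thus $[G]$ and $[G']$ are within $(\epsilon^{1/4}+\sqrt{2C_0}/H)\sqrt v$ of $\phi$ and $\phi'$ in $L^2(\Prob_k)$. For $H$ large and $\epsilon$ small, their covariance is at least $v/4$.

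Replace $F$ by $f$ in $G$ and $G'$, keeping the subtracted constants, and call the results $Y$ and $Y'$. This changes the variables only on an event of probability at most $\epsilon$, so $[Y]$ and $[Y']$ have covariance at least $v/5$. But this covariance is the integral of
\[
 \Prob_k(Y\ge a,Y'\ge a')-\Prob_k(Y\ge a)\Prob_k(Y'\ge a')
\]
over $|a|,|a'|\le H\sqrt v$. By Lemma \ref{lemBK} it is at most $4H^2v\,\Prob_k(\text{meet in }J_k)$. We may take $q_0=1/(20H^2)$.
\end{proof}

\begin{lem}\label{lemshift}
For every good $k$ there is an integer $1\le i\le K\log_2n+1$ with $\frac12\le D_k(2^i)\le1$.
\end{lem}

\begin{proof}
We first bound $D_k(1)$. The variables $F$ and $F\circ\tau_{J_k}$ have the same mean. By Lemma \ref{lem0}(b),
\[
 \|\phi_k-\phi_k\circ\tau\|_1\le\|F-F\circ\tau_{J_k}\|_1=2\Exp(F-F\circ\tau_{J_k})_+\le2(12+12n\beta)\le25 .
\]
By H\"older's inequality and \eqref{good}, $\|\phi_k-\phi_k\circ\tau\|_2\le Cv^{1/3}$ with an absolute constant $C$. As $v\ge M$, we get $D_k(1)<\frac12$.

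Next let $r\ge n^K$ and $\tom=\omega$. By (iii), the geodesics can meet only if $\omega$ or $\tau^r\omega$ lies outside $\G$, which has probability at most $2\beta$. So $D_k(r)>1$ by Lemma \ref{lemmeet}. Now take the first $i$ with $D_k(2^i)\ge\frac12$, and use $D_k(2r)\le2D_k(r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propvar}]
We derive a contradiction from \eqref{contra}. Let $m=\lceil4/q_0\rceil$. There are at least $M/4-2$ good indices of the same parity, and $M\ge\log^2n$. By Lemma \ref{lemshift} and the pigeonhole principle, there are a single $r$ and pairwise nonadjacent good indices
\[
 k_1<l_1<k_2<l_2<\dots<l_{m-1}<k_m
\]
for all of which $\frac12\le D_\cdot(r)\le1$. Let $\tom$ be obtained from $\omega$ by resampling the slabs $J_{l_1},\dots,J_{l_{m-1}}$ independently.

Put $\zeta_l=\phi_l-\phi_l\circ\tau^r$, and
\[
 Z_i=\zeta_{l_i}(\tom_{l_i})-\zeta_{l_i}(\omega_{l_i}),\qquad 1\le i<m .
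\]
These variables are independent and symmetric. Since $D_{l_i}(r)\ge\frac12$, we have $\|Z_i\|_2\ge\sqrt v/2$, while $\|Z_i\|_4\le4(2C_0)^{1/4}\sqrt v$. By the Paley--Zygmund inequality, there is an absolute constant $0<c_1<1$ such that the event
\[
 \mathcal A=\{Z_i\le-\sqrt v/4\text{ for all }i\}
\]
has probability at least $c_1^m$. We estimate in two ways the probability that $\mathcal A$ occurs and the geodesics meet in at least two of the slabs $J_{k_a}$.

{\bf (a) Lower bound.} The event $\mathcal A$ does not depend on the slabs $J_{k_a}$. If $17\sqrt\epsilon\le c_1^m/2$, Lemma \ref{lemmeet} gives $\Prob(\text{meet in }J_{k_a}\mid\mathcal A)\ge q_0/2$ for each $a$. So the number $\nu\le m$ of these slabs in which the geodesics meet satisfies $\Exp(\nu\mid\mathcal A)\ge2$. Hence
\begin{equation}\label{lower}
 \Prob(\mathcal A,\ \nu\ge2)\ge c_1^m/m .
\end{equation}

{\bf (b) Upper bound.} For $a<b$, let $\omega^{ab}$ and $\tom^{ab}$ be obtained from $\omega$ and $\tom$ by exchanging their weights in the slabs $J_{l_i}$, $a\le i<b$. Each has law $\Prob$. Suppose that the four environments $\omega$, $\tau^r\tom$, $\omega^{ab}$, $\tau^r\tom^{ab}$ lie in $\G$. Suppose also that $\gamma(\omega)$ and $\gamma(\tau^r\tom)-ry$ have common points $p$ and $q$ belonging to sites of $J_{k_a}$ and $J_{k_b}$, respectively.

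By (ii), a geodesic never returns to a level more than $3$ below one it has reached. The selected slabs are separated from each other, and from the ends of $J$, by at least $M$ levels. Hence each of the two paths visits $p$ before $q$, and its part between $p$ and $q$ stays in the slab $J$. This part contains all its visits to the exchanged slabs, and no visit to the other resampled slabs.

Now exchange the parts between $p$ and $q$, and translate the second path back by $ry$. We obtain two paths from $0$ to $x$. The weight of the first in $\omega^{ab}$ plus the weight of the second in $\tau^r\tom^{ab}$ equals $f(\omega)+f(\tau^r\tom)$, because each part sees the same weights as before. Therefore
\begin{equation}\label{switch}
 F(\omega^{ab})-F(\omega)+F(\tau^r\tom^{ab})-F(\tau^r\tom)\ge0 .
\end{equation}

To evaluate the left side, carry out the exchange one slab at a time. Changing the slab $J_l$ changes $F$ by the increment of $G_l$. By \eqref{good}, this differs from the increment of $\phi_l$ by at most $2\sqrt{8\epsilon v}$ in $L^2$. So the left side of \eqref{switch} equals
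\[
 \sum_{a\le i<b}Z_i+\mathcal E_{ab},\qquad\|\mathcal E_{ab}\|_2\le12m\sqrt{\epsilon v}.
\]
On $\mathcal A$, the inequality \eqref{switch} thus forces $\mathcal E_{ab}\ge\sqrt v/4$. Summing over $a<b$ and using Chebyshev's inequality,
\begin{equation}\label{upper}
 \Prob(\mathcal A,\ \nu\ge2)\le m^2\bigl(48^2m^2\epsilon+4\beta\bigr).
\end{equation}

The constants $m$ and $c_1$ do not depend on $\epsilon$, and $\beta\le n^{-12}$. So \eqref{lower} and \eqref{upper} are incompatible when $\epsilon$ is a small absolute constant and $n$ is large. This completes the induction.
\end{proof}

\begin{rem}
The pigeonhole step needs more slabs than there are dyadic shifts, so $M$ must be at least of order $\log n$. This is the only source of the factor $\log\log n$ in \eqref{main}.
\end{rem}

\section{First passage percolation and growth models}\label{sec-growth}

In this section $|\cdot|$ is the $\ell^1$ norm, and constants may depend on the dimension and on the law of the weights.

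First, attach i.i.d.\ weights $t_e\ge0$ to the edges of $\Z^d$, and let $T(u,v)$ be the minimal weight of a path from $u$ to $v$.

\begin{thm}\label{thmfpp}
Let $d\ge2$. Assume that $\Exp e^{\alpha t_e}<\infty$ for some $\alpha>0$, and that $\Prob(t_e=0)$ is less than the critical probability of bond percolation on $\Z^d$. Then there is $c>0$ such that, for every $q\ge1$ and all large $|x|$,
\[
 \|T(0,x)-\Exp T(0,x)\|_q\le C_q|x|^{1/2-c/\log\log|x|}.
\]
\end{thm}

\begin{proof}
Under these assumptions geodesics exist, and $g(v)=\lim\Exp T(0,kv)/k$ extends to a norm on $\R^d$ \cite{Ke1}. Alexander \cite{Al} proved that $0\le\Exp T(0,v)-g(v)\le C|v|^{1/2}\log(2+|v|)$. By \cite{DHS2},
\[
 \Prob\bigl(|T(0,v)-\Exp T(0,v)|>r|v|^{1/2}\bigr)\le Ce^{-cr},\qquad r\ge0.
\]
Let $N=|x|$, and let $\G$ be the event that
\[
 |T(u,v)-g(v-u)|\le|v-u|^{1/2}\log^4N\quad\text{for all }u,v\in[-N^2,N^2]^d .
\]
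Then $\Prob(\G^c)\le\exp(-\log^3N)$. On $\G$ the geodesic from $0$ to $x$ stays in $\mathcal T=\{|v|\le CN\}$.

Let $g_x$ be a linear form with $g_x\le g$ and $g_x(x)=g(x)$. If $u$ precedes $v$ on the geodesic, then on $\G$,
\[
 g(u)+g(v-u)+g(x-v)\le g(x)+E,\qquad E=C\sqrt N\log^4N .
\]
Hence $g(v-u)\le g_x(v-u)+E$. Fix $\kappa$ with $\kappa g\ge2|\cdot|$, and round the coefficients of $\kappa g_x$ to get an integer linear form $h_0$. Then $|h_0(v)-\kappa g_x(v)|\le|v|$ for all $v$, and so
\begin{equation}\label{noback}
 |v-u|\le h_0(v-u)+\kappa E\quad\text{whenever $u$ precedes $v$ on the geodesic.}
\end{equation}
Also $N\le h_0(x)\le CN$. As $h_0$ has bounded coefficients, its kernel contains a nonzero integer vector $y$ of bounded length.

Put $n=\lfloor N^{0.4}\rfloor$, $t=h_0(x)/n$ and $h=h_0/t$. Then $t$ is of order $N^{0.6}$, which is much larger than $E$. For $0<k<n$, let $u_k$ be the first vertex of the geodesic with level at least $k$. By \eqref{noback}, the $k$th piece has levels in $(k-2,k+1)$, and $|u_k-u_{k-1}|\le2t$.

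Let $\sigma=\sqrt{3t}\log^4N$, and give the edges the weights $-t_e/\sigma$. Let $\mathcal P$ be the set of pairs in $[-N^2,N^2]^d$ at distance at most $3t$, and put $\Phi(u,v)=-g(v-u)/\sigma$. Then $\G$ is $(n,3)$-regular. Theorem \ref{mainthm} with $u=\log N$ shows that, outside an event of probability $3\exp(-\log^2N)$, $T(0,x)$ is within
\[
 \sigma n^{1/2-c_0/\log\log n}\log N\le N^{1/2-c/\log\log N}
\]
of a constant. Since $\|T(0,x)\|_{2q}\le C_qN$, the exceptional event contributes $O(1)$ to the $L^q$ norm.
\end{proof}

Next, attach i.i.d.\ weights $w_v\ge0$ to the vertices of $\Z^2$. Let $T(u,v)$ now be the maximal weight of an up-right path from $u$ to $v$, omitting the initial vertex. For geometric weights this is the growth model of \cite{Jo}. Put $G_N=T(0,(N,N))$.

\begin{thm}\label{thmlpp}
Assume that $\Exp e^{\alpha w_0}<\infty$ for some $\alpha>0$. Then there is $c>0$ such that, for every $q\ge1$ and all large $N$,
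\[
 \|G_N-\Exp G_N\|_q\le C_qN^{1/2-c/\log\log N}.
\]
\end{thm}

\begin{proof}
We may assume that the weights are not constant. Write $a(v)=\Exp T(0,v)$. Truncate the weights at $\log^4N$ and apply the bounded difference inequality to the antidiagonals. This shows that the event $\G$ on which
\[
 |T(u,v)-a(v-u)|\le|v-u|^{1/2}\log^7N\quad\text{for all }u\le v\text{ in }[-1,N+1]^2
\]
has $\Prob(\G^c)\le\exp(-\log^3N)$. We need three properties of $a$. Let $g_*=\lim\Exp G_N/2N=\sup_N\Exp G_N/2N$ and $a_k=\max_{|v|=k}a(v)$.

First, superadditivity and the symmetry $a(v_1,v_2)=a(v_2,v_1)$ give $2a_k\le\Exp G_k\le2kg_*$. The concentration just proved gives $a_{2k}\le2a_k+C\sqrt k\log^7(2k)$. Iterating this, and using $a_{2k}\ge\Exp G_k$, we obtain
\begin{equation}\label{lpp1}
 a(v)\le g_*|v|,\qquad\Exp G_N\ge2Ng_*-C\sqrt N\log^7N .
\end{equation}

Second, $g_*\ge\Exp G_1/2>\Exp w_0$. The number of paths to $v$ is $e^{o(|v|)}$ as $\min(v_1,v_2)/|v|\to0$. By the exponential moment, there is therefore $b>0$ such that
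\begin{equation}\label{lpp2}
 a(v)\le(g_*-b)|v|\qquad\text{if }\min(v_1,v_2)\le b|v| .
\end{equation}

Third, delete a uniformly chosen row among the rows $1,\dots,v_2$. The remaining weights are i.i.d., and the remaining vertices of a geodesic lie on an up-right path. The same applies to columns, and so
\begin{equation}\label{lpp3}
 0\le a(v)-a(v-e_i)\le a(v)/v_i,\qquad i=1,2 .
\end{equation}

Put $n=\lfloor N^{0.4}\rfloor$, $t=2N/n$, $h(v)=(v_1+v_2)/t$ and $y=(1,-1)$. Let $u_k$ be the first vertex of the geodesic with level at least $k$. On $\G$, both coordinates of $u_k-u_{k-1}$ are at least $bt/2$. Indeed, otherwise \eqref{lpp1} and \eqref{lpp2}, applied to this piece and to the parts before and after it, would give
\[
 G_N\le2Ng_*-bt/2+C\sqrt N\log^7N,
\]
which contradicts the lower bound in \eqref{lpp1}. By \eqref{lpp3}, moving an endpoint of a piece by $y$ then changes $a$ by $O(1)$.

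Divide the weights by $\sigma=\sqrt{2t}\log^7N$. Let $\mathcal P$ be the set of pairs $u\le v$ in $[-1,N+1]^2$ with $|v-u|\le2t$, and put $\Phi(u,v)=a(v-u)/\sigma$ and $\mathcal T=[0,N]^2$. Then $\G$ is $(n,3)$-regular, and we conclude as in Theorem \ref{thmfpp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} 25 (1997), 30--55.

\bibitem{BDJ} J. Baik, P. Deift and K. Johansson, On the distribution of the length of the longest increasing subsequence of random permutations, \emph{J. Amer. Math. Soc.} 12 (1999), 1119--1178.

\bibitem{BDR} J. Baik, P. Deift and E. M. Rains, A Fredholm determinant identity and the convergence of moments for random Young tableaux, \emph{Comm. Math. Phys.} 223 (2001), 627--672.

\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, arXiv:2312.14143; and its sequel, Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, preprint.

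\bibitem{BR} M. Bena\"im and R. Rossignol, Exponential concentration for first passage percolation through modified Poincar\'e inequalities, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44 (2008), 544--573.

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, \emph{Ann. Probab.} 31 (2003), 1970--1978.

\bibitem{Be} J. van den Berg, A note on disjoint-occurrence inequalities for marked Poisson point processes, \emph{J. Appl. Probab.} 33 (1996), 420--426.

\bibitem{BK} J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} 22 (1985), 556--569.

\bibitem{BB} B. Bollob\'as and G. Brightwell, The height of a random partial order: concentration of measure, \emph{Ann. Appl. Probab.} 2 (1992), 1009--1018.

\bibitem{BW} B. Bollob\'as and P. Winkler, The longest chain among random points in Euclidean space, \emph{Proc. Amer. Math. Soc.} 103 (1988), 347--353.

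\bibitem{Bu} D. L. Burkholder, Distribution function inequalities for martingales, \emph{Ann. Probab.} 1 (1973), 19--42.

\bibitem{DHS1} M. Damron, J. Hanson and P. Sosoe, Sublinear variance in first-passage percolation for general distributions, \emph{Probab. Theory Related Fields} 163 (2015), 223--258.

\bibitem{DHS2} M. Damron, J. Hanson and P. Sosoe, Subdiffusive concentration in first-passage percolation, \emph{Electron. J. Probab.} 19 (2014), no. 109.

\bibitem{Fr} D. A. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975), 100--118.

\bibitem{Gr} B. T. Graham, Sublinear variance for directed last-passage percolation, \emph{J. Theoret. Probab.} 25 (2012), 687--702.

\bibitem{HP} Z. Himwich and S. Parekh, The directed landscape is a black noise, arXiv:2404.16801.

\bibitem{Jo} K. Johansson, Shape fluctuations and random matrices, \emph{Comm. Math. Phys.} 209 (2000), 437--476.

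\bibitem{Ke1} H. Kesten, Aspects of first passage percolation, in \emph{Lecture Notes in Math.} 1180, Springer, 1986, 125--264.

\bibitem{Ke2} H. Kesten, On the speed of convergence in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993), 296--338.

\bibitem{Rh} W. T. Rhee, On rates of convergence for common subsequences and first passage time, \emph{Ann. Appl. Probab.} 5 (1995), 44--48.

\bibitem{St} J. M. Steele, Limit properties of random variables associated with a partial ordering of $\R^d$, \emph{Ann. Probab.} 5 (1977), 395--403.

\bibitem{Ta} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, \emph{Publ. Math. IH\'ES} 81 (1995), 73--205.

\end{thebibliography}

\end{document}
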